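\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand\CC{\mathbb{C}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\FF{\mathbb{F}}
\newcommand\PP{\mathbb{P}}
\newcommand\GG{\mathbb{G}}
\newcommand\OO{\mathcal{O}}
\newcommand\cA{\mathcal{A}}
\newcommand\cC{\mathcal{C}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Stable irrationality via reduction modulo 2]{Stable irrationality of an explicit cubic threefold \\ via reduction modulo 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

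\begin{abstract}
In characteristic $2$, the product of two exact differentials on a curve has a square root. This gives an obstruction to an abelian variety being a direct factor of a product of Jacobians. It is used to show that the complex cubic threefold
\[
x_1^2x_2+x_3^2x_4+x_5^3+t\,x_1x_2(x_2+x_3)+(t+2)\,x_3x_4(x_4+x_1)=0
\]
is not stably rational for any transcendental number $t$. The same holds for every cubic over $\ZZ[t]$ congruent to this one modulo $8$. Some of these cubics have an absolutely simple intermediate Jacobian.
\end{abstract}

\maketitle

\section{Introduction}

Clemens and Griffiths \cite{CG} showed that a smooth complex cubic threefold $X$ is irrational, because its intermediate Jacobian $(J(X),\theta)$ is not a product of Jacobians of curves. To exclude stable rationality, that is, the rationality of $X\times\PP^n$ for some $n$, one needs a stronger property of $J(X)$. It is supplied by the following criterion.

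\begin{thm}[Voisin {\cite[Theorem 1.7]{Vo}}]\label{thm:voisin}
A smooth complex cubic threefold $X$ has universally trivial $\mathrm{CH}_0$ if and only if the minimal class $\theta^4/4!$ is the class of an algebraic $1$-cycle on $J(X)$. In particular this class is algebraic when $X$ is stably rational or retract rational.
\end{thm}

The criterion was shown to give an obstruction only recently:

\begin{thm}[Engel--de Gaay Fortman--Schreieder {\cite[Theorem 1.3]{EGS}}]\label{thm:EGS}
If $X$ is a very general complex cubic threefold, then the class of every curve on $J(X)$ is an even multiple of $\theta^4/4!$.
\end{thm}

Some genericity is necessary here. Although $X\times\PP^1$ is never rational, by Gong and Xu \cite{GX}, Tschinkel and Zhang \cite{TZ} have found smooth cubic threefolds over $\QQ$ which are stably rational. Theorem \ref{thm:EGS} is proved with a ten-parameter degeneration and the theory of matroids, and it applies to the cubics whose ten moduli are algebraically independent over $\QQ$.

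For ordinary rationality, there is an arithmetic method which treats one equation at a time. Markushevich and Roulleau \cite{MR} wrote down a cubic threefold over $\ZZ$ and proved, by reduction modulo $3$, that its intermediate Jacobian is absolutely simple and is not a Jacobian. Their argument does not address stable rationality.

Here we show that a reduction modulo $2$ does reach stable rationality, provided the equation involves one transcendental number. Put
\begin{equation}\label{eq:F}
F_t=x_1^2x_2+x_3^2x_4+x_5^3+t\,x_1x_2(x_2+x_3)+(t+2)\,x_3x_4(x_4+x_1).
\end{equation}

\begin{thm}\label{thm:main}
Let $t\in\CC$ be transcendental, let $d$ be an odd integer, and let $G$ be any cubic form in $x_1,\dots,x_5$ with coefficients in $\ZZ[t]$. Then the cubic threefold $X=\{dF_t+8G=0\}\subset\PP^4_\CC$ is smooth, and:
\begin{enumerate}
\item[a)] $J(X)$ is not a direct factor of a product of Jacobians of curves, nor of an abelian variety related to such a product by an isogeny of odd degree;
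\item[b)] no odd multiple of $\theta^4/4!$ is algebraic;
\item[c)] $X$ is neither stably rational nor retract rational.
\end{enumerate}
\end{thm}

Polarizations play no role in a), and the genera of the curves are arbitrary. For instance, the cubic $F_\pi=0$ is not stably rational. The examples are defined over $\QQ(t)$ and are Zariski dense among all cubic threefolds. Since the hypothesis is a congruence modulo $8$, the theorem applies to the transcendental members of a positive proportion of all pencils spanned by two integral cubic forms.

The reductions at odd primes can be prescribed freely. In particular, the example of \cite{MR} can be strengthened as follows.

\begin{thm}\label{thm:simple}
Let $H$ be the integral cubic form of \cite{MR}, recalled in \eqref{eq:H} below. The cubic threefold $X_t=\{3F_t-8H=0\}$ over $\ZZ[t]$ has good reduction $\{H=0\}$ modulo $3$. Moreover:
\begin{enumerate}
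\item[a)] for every transcendental $t\in\CC$, the abelian variety $J(X_t)$ is simple and is not a direct factor of a product of Jacobians, and $X_t$ is not stably rational;
\item[b)] for every $n\in\ZZ$, the abelian variety $J(X_n)_{\CC}$ is simple. Given $N$, only finitely many of these varieties contain an effective $1$-cycle of class $m\,\theta^4/4!$ with $m\leq N$ odd.
\end{enumerate}
\end{thm}

The case $N=1$ of b) is the property of not being a Jacobian. We do not obtain a stably irrational complex cubic threefold defined over a number field; see Remark \ref{rem:numberfields}.

In Section 2 we observe that, in characteristic $2$, a realization of an abelian variety as a direct factor of a Jacobian yields a product $*$ of its exact $1$-forms, with $\alpha*\alpha=\alpha$. The underlying fact about curves is the one behind their canonical theta characteristic \cite{Mu}. In Section 3 we show that along a certain pencil of cubics over $\overline{\FF}_2$ this product must satisfy a linear condition. The reason is that the Hodge bundle of the pencil is unstable, as it is for the families of Moret-Bailly \cite{MB}.

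In Section 4 we degenerate $X$ to three such pencils, attached to one cubic in characteristic $2$, and find that the three conditions are incompatible. Reduction modulo $2$ was used in rationality questions, in a different way, by Koll\'ar \cite{Ko} and Totaro \cite{To}. The idea of comparing several limits of a curve along a connected fiber of an alteration appears in \cite{EGS}. Theorem \ref{thm:simple} is deduced in Section 5.

\section{Preliminaries}

We write $k=\overline{\FF}_2$ and fix a primitive cube root of unity $\eps\in k$. For a smooth group scheme $A$ over a ring, $\omega_A$ denotes the module of invariant $1$-forms.

\subsection{Cubic threefolds}

Let $V=\ZZ^5$, so that $V^*$ consists of the linear forms in five variables. Let $U$ be the $\ZZ_{(2)}$-scheme of cubic forms defining smooth threefolds. The Fano scheme of lines $\Sigma\to U$ is smooth and projective of relative dimension $2$ \cite{AK}. Over $\CC$, the Picard variety of the Fano surface of $X$ is isomorphic to $J(X)$ \cite{CG}. We need to know its $1$-forms in characteristic $2$. The computation uses a Koszul complex, as in \cite{AK}.

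\begin{lem}\label{lem:hodge}
The groups $\Pic^0$ of the fibers of $\Sigma\to U$ form an abelian scheme $J\to U$. If $X=\{F=0\}$ is a smooth cubic threefold over a ring $R$ of characteristic $2$, then there is an isomorphism
\[
\omega_{J(X)}\simeq V^*\otimes R,
\]
compatible with base change and with linear substitutions of determinant $1$.
\end{lem}

\begin{proof}
We first work over $\FF_2$; all identifications will be $\mathrm{SL}_5$-equivariant. Let $\GG$ be the Grassmannian of lines in $\PP^4$, let $Q$ be the dual of its tautological subbundle, and let $\OO(1)=\det Q$. For $n\geq0$, the bundle $S^nQ(m)$ has the same cohomology as the line bundle $\OO_{\PP^4}(n)\boxtimes\OO_\GG(m)$ on the variety of pairs (point $\in$ line). This variety is the $\PP^3$-bundle over $\PP^4$ of lines in $T=(V\otimes\OO)/\OO(-1)$. Pushing forward to $\PP^4$, we find:
\begin{itemize}
\item $S^nQ(m)$ has no cohomology for $m=-1,-2,-3$;
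\item $H^i(S^4Q(-4))=H^{i-3}(\PP^4,\OO(1))$, which is $V^*$ for $i=3$ and $0$ otherwise;
\item $H^i(S^3Q(-5))=H^{i-3}(\PP^4,T\otimes\OO(-1))=0$ for all $i$.
\end{itemize}

Put $M_j=\Lambda^j(S^3Q)\otimes\OO(-5)$. Then $M_0=\OO(-5)$ has cohomology only in degree $6$, and $M_4=\OO(1)$ only in degree $0$. The bundle $M_1$ has no cohomology. Denote by $Q^{(2)}$ the Frobenius pullback of $Q$. Since $S^3Q\simeq Q\otimes Q^{(2)}$, we have $M_3\simeq(S^3Q)^*(1)\simeq S^3Q(-2)$, which has no cohomology either.

For $M_2$, consider the Wronskian $M_2\to S^4Q(-4)$. In an affine coordinate $z$ on a line, it is given by $z^a\wedge z^b\mapsto(b-a)z^{a+b-1}$. As representations of $\mathrm{SL}_2$, its kernel has weights $-2,0,2$ and its cokernel has weights $-2,2$. So both are extensions of bundles among $\OO(-2)$ and $Q^{(2)}(-3)$. These have no cohomology, in view of the exact sequence
\[
0\to Q^{(2)}(-3)\to S^2Q(-3)\to\OO(-2)\to0 .
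\]
Hence the only cohomology of $M_2$ is $H^3(M_2)=V^*$.

The Fano surface $\Sigma_X$ is the zero scheme of a fiberwise regular section of $S^3Q$ on $\GG_R$. Thus $\OO_{\Sigma_X}$ is resolved by the bundles $\Lambda^j(S^3Q)^*$, which are the Serre duals of the $M_j$. The nonzero terms of the resulting spectral sequence are in bidegrees $(0,0)$, $(-2,3)$ and $(-4,6)$, so it degenerates. Therefore
\[
H^0(\Sigma_X,\OO)=R,\qquad H^1(\Sigma_X,\OO)\simeq V\otimes R .
\]

It follows that all the fibers of $\Pic_{\Sigma/U}$ have a $5$-dimensional tangent space. They have dimension at least $5$ by semicontinuity, so they are smooth of dimension $5$. As $U$ is reduced, their identity components form an abelian scheme \cite[Proposition 9.5.20]{Kl}. Its module of invariant forms is dual to $H^1(\Sigma_X,\OO)$.
\end{proof}

From now on, in characteristic $2$, we identify the $1$-forms on $J(X)$ with linear forms. A substitution of determinant $1$ which preserves $F$ then acts on them through an automorphism of $J(X)$.

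\subsection{Direct factors of Jacobians}

A \emph{nodal curve} will be a reduced projective curve, possibly disconnected, with at most ordinary double points, or a flat family of such curves. Its Jacobian $J(C)=\Pic^0(C)$ is a semiabelian scheme \cite[Theorem 9.4.1]{BLR}. By Serre duality, $\omega_{J(C)}$ is the module of global sections of the dualizing sheaf of $C$, compatibly with base change.

\begin{defn}
An \emph{odd splitting} of a semiabelian scheme $A$ consists of a nodal curve $C$ over the same base and of homomorphisms
\[
A\xrightarrow{\ i\ }J(C)\xrightarrow{\ p\ }A
\]
such that $p\circ i$ is the multiplication by an odd integer.
\end{defn}

\begin{lem}\label{lem:split}
A complex principally polarized abelian variety $(A,\theta)$ of dimension $g$ has an odd splitting, with $C$ smooth, in each of the following cases:
\begin{enumerate}
\item[a)] some product $A\times A'$ is related to a product of Jacobians by an isogeny of odd degree;
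\item[b)] an odd multiple of $\theta^{g-1}/(g-1)!$ is algebraic.
\end{enumerate}
\end{lem}

\begin{proof}
Case a) is clear, since an isogeny of odd degree divides the multiplication by an odd integer.

In case b), write $m\,\theta^{g-1}/(g-1)!=\sum n_j[Z_j]$ with irreducible curves $Z_j$. Let $C_j$ be the normalization of $Z_j$, let $f_j:J(C_j)\to A$ be the induced homomorphism, and let $f_j':A\to J(C_j)$ be its dual. The class of a $1$-cycle is an alternating form on $H^1(A,\ZZ)$, which the polarization turns into an endomorphism. Under this correspondence $[Z_j]$ gives $f_jf_j'$, and the minimal class gives the identity. Thus $\sum n_jf_jf_j'=m$, and we take $C=\coprod C_j$, $i=(n_jf_j')_j$ and $p=\sum f_j$.
\end{proof}

\subsection{Exact forms in characteristic $2$}

Let $A$ be an abelian variety over an algebraically closed field of characteristic $2$. We call a form $\alpha\in\omega_A$ \emph{exact} if it is locally the differential of a function. The exact forms are the kernel of the Cartier operator $\mathsf{C}:\omega_A\to\omega_A$. This operator is additive, satisfies $\mathsf{C}(c\alpha)=c^{1/2}\mathsf{C}(\alpha)$ for scalars $c$, and commutes with the automorphisms of $A$.

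\begin{lem}\label{lem:exact}
Let $X=\{v^3+f=0\}$ be a smooth cubic threefold, where $f$ is a form in the four variables other than $v$. Let $g$ be a substitution of these four variables which has determinant $1$ and preserves $f$. Then $g\alpha-\alpha\in\omega_{J(X)}$ is exact for every linear form $\alpha$ in these variables.
\end{lem}

\begin{proof}
Let $h$ multiply $v$ by $\eps^2$ and the other variables by $\eps$. It preserves the equation and has determinant $1$. We have $h\,\mathsf{C}(\alpha)=\mathsf{C}(\eps\alpha)=\eps^2\mathsf{C}(\alpha)$. So $\mathsf{C}(\alpha)$ is a multiple of $v$, and it is fixed by $g$. Hence $\mathsf{C}(g\alpha-\alpha)=0$.
\end{proof}

Suppose now that $(C,i,p)$ is an odd splitting of $A$, and let $\alpha,\beta\in\omega_A$ be exact. The map $p$ kills the toric part of $J(C)$, so it factors through the Jacobian of the normalization $\widetilde C$. Therefore $p^*\alpha$ and $p^*\beta$ are regular and locally exact $1$-forms on $\widetilde C$.

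Let $z$ be a separating function on a component of $\widetilde C$. Every rational function on this component can be written as $a^2+b^2z$, and its differential is $b^2dz$. So $p^*\alpha=b_1^2\,dz$ and $p^*\beta=b_2^2\,dz$, and the quadratic differential $p^*\alpha\cdot p^*\beta$ is the square of $b_1b_2\,dz$. This square root is unique, and it is regular on $\widetilde C$ because its square is. It is thus an element of $\omega_{J(C)}$, and we define
\[
\alpha*\beta=i^*\sqrt{p^*\alpha\cdot p^*\beta}\ \in\ \omega_A .
\]
This product is symmetric and additive in each argument. Since $i^*p^*$ is the identity of $\omega_A$, it satisfies
\begin{equation}\label{eq:rules}
(c\alpha)*\beta=c^{1/2}(\alpha*\beta),\qquad \alpha*\alpha=\alpha .
\end{equation}
It depends on the splitting, but it does not change when $C$ is replaced by $\widetilde C$.

In the rest of the paper, $K$ denotes an algebraically closed field of transcendence degree $1$ over $k$. A \emph{place} of $K$ is a valuation ring $R\subsetneq K$ with fraction field $K$. It has residue field $k$ and is defined by an absolute value $|\cdot|$. An element of $K$ which is integral at all places lies in $k$.

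\begin{lem}\label{lem:spec}
Let $R$ be a place of $K$, and let $\cA$ be a semiabelian scheme over $R$ whose generic fiber $A$ is an abelian variety. Let $(\cC,i,p)$ be an odd splitting of $\cA$, and let $\alpha,\beta\in\omega_\cA$ be exact on $A$. Then $\alpha*\beta\in\omega_\cA$.

If moreover $\cA$ is an abelian scheme and the reductions $\bar\alpha,\bar\beta$ are exact, then $\alpha*\beta$ reduces to the product $\bar\alpha*\bar\beta$ defined by the special fiber of the splitting.
\end{lem}

\begin{proof}
Let $\gamma\in\omega_{J(\cC)}\otimes K$ be the square root of $p^*\alpha\cdot p^*\beta$. Suppose that $\gamma$ is not in the free $R$-module $\omega_{J(\cC)}$. Then there is a scalar $c$ with $|c|<1$ such that $c\gamma$ is integral and has nonzero reduction. The square of this reduction is zero, because $(c\gamma)^2=c^2\,p^*\alpha\cdot p^*\beta$. This is impossible for a section of a line bundle on the reduced curve $\cC_k$.

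So $\gamma$ is integral, and its reduction is the square root of $p^*\bar\alpha\cdot p^*\bar\beta$. Both assertions follow by applying $i^*$.
\end{proof}

By the semistable reduction theorem, an abelian variety $A$ over $K$ has a semiabelian model $\cA$ at every place $R$, and homomorphisms extend to these models \cite[Section 7.4]{BLR}. The lattice $\omega_\cA$ defines an ultrametric norm on $\omega_A$,
\[
\|\alpha\|=\min\{|c|:\ \alpha\in c\,\omega_\cA\},
\]
which is invariant under the automorphisms of $A$. Suppose that $A=J(X)$, where $X$ has an equation over $R$ with smooth reduction. Then, by Lemma \ref{lem:hodge}, the norm of a linear form is the largest absolute value of its coefficients.

\begin{cor}\label{cor:norm}
For any odd splitting of an abelian variety $A$ over $K$, any exact forms $\alpha,\beta\in\omega_A$ and any place of $K$, one has
\[
\|\alpha*\beta\|^2\leq\|\alpha\|\,\|\beta\| .
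\]
\end{cor}

\begin{proof}
We may assume that $C$ is smooth and, by \eqref{eq:rules}, that $\|\alpha\|=\|\beta\|=1$. The curve $C$ extends to a nodal curve over $R$, whose Jacobian is the semiabelian model of $J(C)$. So the splitting extends over $R$, and Lemma \ref{lem:spec} applies.
\end{proof}

\section{A pencil of cubics in characteristic $2$}

Let $u\in K\setminus k$ and $a_1,a_2\in K$. In this section the coordinates are called $x,w,y_1,y_2,v$, and $Y\subset\PP^4_K$ is the cubic
\begin{equation}\label{eq:Y}
x^2w+xw^2+y_1^3+y_2^3+v^3+x\,(u\,y_1y_2+a_1y_1^2+a_2y_2^2)=0 .
\end{equation}
An equation of this shape is smooth for all values of $u,a_1,a_2$ in a field of characteristic $2$. Indeed, the vanishing of the partial derivatives with respect to $w,y_1,y_2,v,x$ forces successively that of $x,y_1,y_2,v,w$.

\begin{prop}\label{prop:pencil}
Every form $\beta\in Kx+Ky_1+Ky_2$ is exact on $J(Y)$. For any odd splitting of $J(Y)$, one has
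\[
x*\beta\in Kx+Kv .
\]
\end{prop}

\begin{proof}
We begin by normalizing the equation. Given $b_1,b_2\in K$, put $c_1=b_1^2+ub_2$ and $c_2=b_2^2+ub_1$, and consider the substitution
\begin{equation}\label{eq:subst}
y_j\mapsto y_j+b_jx,\qquad w\mapsto w+c_1y_1+c_2y_2+c_0x ,
\end{equation}
which fixes $x$ and $v$. By the choice of $c_1$ and $c_2$, it creates no terms in $x^2y_1$ or $x^2y_2$. The new coefficient of $x^3$ is $c_0^2+c_0$ plus a quantity independent of $c_0$, and we choose $c_0$ to make it vanish. The result is the equation \eqref{eq:Y} with $(a_1,a_2)$ replaced by
\[
(a_1+b_1+b_1^4+u^2b_2^2,\ \ a_2+b_2+b_2^4+u^2b_1^2).
\]
As a function of $(b_1,b_2)$, this is a finite map $K^2\to K^2$, so it takes the value $(0,0)$. The substitution has determinant $1$ and preserves the subspaces in the statement. We may therefore assume that $a_1=a_2=0$.

The following substitutions now preserve the equation and have determinant $1$:
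\begin{itemize}
\item $\iota:w\mapsto w+x$;
\item $g:(y_1,y_2)\mapsto(\eps y_1,\eps^2y_2)$;
\item the exchange of $y_1$ and $y_2$;
\item for each root $b$ of $b^3+u^2b+1=0$, the substitution $\tau_b$ given by \eqref{eq:subst} with $b_1=b_2=b$. Here $c_1=c_2=b^{1/2}$.
\end{itemize}
Lemma \ref{lem:exact}, applied to $\iota$ and $g$, shows that $x$, $y_1$ and $y_2$ are exact. Since $x*x=x$, it remains to treat $\beta=y_1$ and $\beta=y_2$. For a linear form $\eta$, denote by $\ell_1(\eta)$, $\ell_2(\eta)$, $\ell_3(\eta)$ the coefficients of $y_1$, $y_2$, $w$. We have to prove that they vanish for $\eta=x*\beta$.

Consider first a place with $|u|\leq1$. There $Y$ has smooth reduction, so $\|x\|=\|\beta\|=1$. By Corollary \ref{cor:norm}, $|\ell_j(x*\beta)|\leq1$ for $j=1,2,3$.

Consider next a place with $|u|>1$. The forms $y_1$ and $y_2$ have the same norm $\rho$, because an automorphism exchanges them. The lines $Ky_1$ and $Ky_2$ are eigenspaces of $g$, and the projectors onto them are polynomials in $g$ with coefficients in $k$. Hence, for all $\eta$,
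\begin{equation}\label{eq:coeff}
|\ell_j(\eta)|\,\rho\leq\|\eta\|
\end{equation}
when $j=1,2$.

Since $|u|>1$, the polynomial $b^3+u^2b+1$ has a root with $|b|>1$. We have $\ell_1(\tau_b\eta-\eta)=b^{1/2}\ell_3(\eta)$ and $\|\tau_b\eta-\eta\|\leq\|\eta\|$, so \eqref{eq:coeff} holds for $j=3$ as well. Moreover $bx=\tau_by_1-y_1$, so $\|x\|\leq\rho/|b|<\rho$. Corollary \ref{cor:norm} then gives $\|x*\beta\|<\rho$, and \eqref{eq:coeff} gives $|\ell_j(x*\beta)|<1$ for $j=1,2,3$.

Thus the three coefficients are integral at all places, and so belong to $k$. As $u\notin k$, there is a place with $|u|>1$, and at this place they have absolute value less than $1$. Hence they are zero.
\end{proof}

\section{From characteristic $2$ to $J(X)_{\CC}$}

We now prove Theorem \ref{thm:main}. By Lemma \ref{lem:split} and Theorem \ref{thm:voisin}, it is enough to show that $X$ is smooth and that $J(X)$ has no odd splitting with a smooth curve.

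Let $W$ be the ring of Witt vectors of $k$, and put
\[
\Lambda=W[s,r,r^{-1}]\big/\big(s^3(1-r^3)-2\big).
\]
This ring is flat over $W$, and its generic fiber is a smooth irreducible curve. Its special fiber consists of the curve $B=\{s=0\}$ and of three affine lines $L_\zeta=\{r=\zeta\}$, one for each cube root of unity $\zeta\in k$. Each $L_\zeta$ meets $B$ in one point $P_\zeta$. Outside $B$ the ring is smooth over $W$. At a closed point of $B$, its equation is congruent to $-2$ modulo the square of the maximal ideal. So $\Lambda$ is a regular domain of dimension $2$.

We embed $\ZZ[t]$ in $\Lambda$ by $t=(rs)^3$, so that $t+2=s^3$. The substitution
\[
(x_1,x_2,x_3,x_4,x_5)\mapsto\big(rs\,x_1,\ (rs)^{-2}x_2,\ s\,x_3,\ s^{-2}x_4,\ x_5\big)
\]
transforms $F_t$ into
\begin{equation}\label{eq:model}
\Phi+rs^3\,x_1x_3(rx_2+x_4),
\end{equation}
where
\[
\Phi=x_1^2x_2+x_1x_2^2+x_3^2x_4+x_3x_4^2+x_5^3 .
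\]
It transforms $8G/d$ into a form with coefficients in $8s^{-6}\Lambda=2(1-r^3)^2\Lambda$. Hence $F_t+8G/d$ becomes a cubic form over $\Lambda$ which is congruent to \eqref{eq:model} modulo $2$.

Let $S\subset\Spec\Lambda$ be the open set over which this form defines a smooth cubic. Along $B$ the form equals $\Phi$, whose partial derivatives in characteristic $2$ are the squares of the five variables. So $S$ contains $B$. In particular $S$ is not empty, and $X$ is smooth. Let $\cA\to S$ be the abelian scheme given by Lemma \ref{lem:hodge}.

The forms $x_1$ and $x_3$ are exact on the fibers of $\cA$ over $B$. This follows from Lemma \ref{lem:exact}, applied to the automorphisms $x_2\mapsto x_2+x_1$ and $x_4\mapsto x_4+x_3$ of $\Phi$. Over the three lines we have the following.

\begin{lem}\label{lem:lines}
The forms $x_1$ and $x_3$ are exact on the geometric generic fiber of $\cA$ over $L_\zeta$. For any odd splitting of this fiber, the product $(\zeta x_1+x_3)*x_3$ is a linear combination of $\zeta x_1+x_3$ and $x_5$.
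\end{lem}

\begin{proof}
Let $K=\overline{k(s)}$, and put $r=\zeta$ in \eqref{eq:model}. In the coordinates
\[
x=\zeta x_1+x_3,\quad w=\zeta x_2,\quad y=x_3,\quad z=\zeta x_2+x_4,\quad v=x_5,
\]
the equation reads
\[
x^2w+xw^2+v^3+(1+s^3)y^2z+yz^2+s^3xyz=0 .
\]
Choose $e\in K$ with $e^3=1+s^3$, and put $y'=e^2y$, $z'=z/e$ and $u=s^3/e$. Then $u\notin k$, and the last three terms become $y'^2z'+y'z'^2+u\,xy'z'$. Finally put $y_1=y'+\eps z'$ and $y_2=y'+\eps^2z'$. We have
\[
y'^2z'+y'z'^2=y_1^3+y_2^3,\qquad y'z'=y_1y_2+(y'+z')^2,
\]
so the equation takes the shape \eqref{eq:Y}. The forms $x_1$ and $x_3$ lie in $Kx+Ky_1+Ky_2$, and Proposition \ref{prop:pencil} applies.

Our change of coordinates is the product of a substitution of determinant $1$ and a scalar. The scalar only rescales the equation, and hence the isomorphism of Lemma \ref{lem:hodge}, which does not affect the conclusion.
\end{proof}

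Assume now that $J(X)_\CC$ has an odd splitting with a smooth curve $C$. We will reach a contradiction in three steps.

\medskip
\emph{Step 1: spreading out the splitting.}
The splitting is defined over a finitely generated $\overline{\QQ(t)}$-algebra. Specializing at a closed point, we may assume that it is defined over $\overline{\QQ(t)}$. It then gives a splitting of $\cA$ over a finite extension of the function field of $S$.

After a further extension, we mark three points on each geometric component of $C$. The moduli stacks of stable pointed curves are covered by schemes projective over $\ZZ$ \cite[2.24]{dJ}. So there is a normal integral scheme $S'$, with a proper, surjective and generically finite map $S'\to S$, over which $C$ extends to a nodal curve $\cC$. A homomorphism between semiabelian schemes over a normal noetherian base extends from a dense open set to the whole base \cite[Proposition I.2.7]{FC}. We thus obtain an odd splitting $(\cC,i,p)$ of $\cA\times_SS'$. It defines a product $*$ at every geometric point of $S'$ of characteristic $2$.

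\medskip
\emph{Step 2: the product is constant above $B$.}
Let $S'\to S''\to S$ be the Stein factorization. Choose an irreducible curve $B''\subset S''$ mapping onto $B$, and let $B'$ be its reduced inverse image in $S'$. Since $S'\to S''$ is proper with connected fibers, $B'$ is a connected curve over $k$, possibly reducible. Over $B'$ the cubic is the constant cubic $\Phi=0$.

Let $K$ be an algebraic closure of the function field of a component of $B'$. The form $\Phi$ has smooth reduction at every place of $K$. By Corollary \ref{cor:norm}, the coefficients of $x_1*x_3\in V^*\otimes K$ are integral at all places, so they lie in $k$. By Lemma \ref{lem:spec}, this constant is the value of $x_1*x_3$ at every closed point of the component. As $B'$ is connected, there is a single linear form
\[
\eta=\eta_1x_1+\dots+\eta_5x_5,\qquad \eta_j\in k,
\]
such that $x_1*x_3=\eta$ at all closed points of $B'$.

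\medskip
\emph{Step 3: the three conditions.}
Fix $\zeta$, and choose a point $P''\in B''$ over $P_\zeta$. The scheme $S$ is normal, and $S''$ is integral and finite over it. By the going-down theorem, there is an irreducible curve $L''\subset S''$ through $P''$ which dominates $L_\zeta$. Let $L'\subset S'$ be an irreducible closed curve dominating $L''$. By properness it contains a closed point $P'$ over $P''$, and $P'$ lies on $B'$.

Lemma \ref{lem:lines} applies at the geometric generic point of $L'$. Using Lemma \ref{lem:spec} at a place centered at $P'$, we see that its conclusion also holds at $P'$. By \eqref{eq:rules}, and since $\zeta^{1/2}=\zeta^2$, this says that
\[
(\zeta x_1+x_3)*x_3=\zeta^2\eta+x_3\ \in\ k\,(\zeta x_1+x_3)+k\,x_5 .
\]
Comparing the coefficients of $x_1$ and $x_3$, we get $\zeta^2\eta_1=\zeta(\zeta^2\eta_3+1)$, that is,
\[
\zeta\eta_1+\zeta^2\eta_3+1=0 .
\]
This holds for $\zeta=1,\eps,\eps^2$, with the same $\eta$. The sum of the three equations is $1=0$, which is absurd. Theorem \ref{thm:main} is proved.

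\section{Examples with simple intermediate Jacobian}

The cubic form of \cite[Section 3]{MR} is
\begin{equation}\label{eq:H}
\begin{aligned}
H={}&x_1^3+2x_1^2x_2+2x_1x_2^2+x_1^2x_3+2x_1x_2x_3+2x_1x_3^2+2x_2x_3^2+x_3^3\\
&+x_1^2x_4+2x_1x_2x_4+x_2^2x_4+x_2x_3x_4+x_1x_4^2+2x_3x_4^2+x_4^3+x_2^2x_5\\
&+2x_2x_3x_5+2x_3^2x_5+x_1x_4x_5+x_2x_4x_5+x_4^2x_5+x_2x_5^2+2x_4x_5^2+x_5^3 .
\end{aligned}
\end{equation}
We use two facts proved there. First, $\{H=0\}$ is smooth over $\FF_3$, and its intermediate Jacobian over $\FF_3$ is absolutely simple. Second, an abelian variety over $\QQ$ with an absolutely simple good reduction remains simple over $\CC$ \cite[Section 4]{MR}.

\begin{proof}[Proof of Theorem \ref{thm:simple}]
We have $3F_t-8H\equiv H\pmod 3$. So for every integer $n$ the cubic $X_n$ is smooth, and $J(X_n)_\CC$ is simple by the two facts above. The geometric generic fiber of the abelian scheme $J(X_t)$ specializes to $J(X_0)$, so it is simple too. Thus $J(X_t)$ is simple for transcendental $t$. The other assertions of a) are Theorem \ref{thm:main} with $d=3$ and $G=-H$.

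For b), fix an odd integer $m>0$. The effective $1$-cycles of class $m\,\theta^4/4!$ on the varieties $J(X_t)$, for $t\in\CC$ with $X_t$ smooth, are parametrized by finitely many components of a relative Chow variety. The values of $t$ for which such a cycle exists therefore form a constructible subset of $\CC$. By Theorem \ref{thm:main} it contains no transcendental number, so it is finite.
\end{proof}

\begin{rem}
The hypothesis on $t$ cannot be removed from Theorem \ref{thm:main}. For any integral cubic form $E$, the theorem applies to the family $F_t+64t^2(E-F_{1/8})$, whose member at $t=1/8$ is $E$. One may take for $E$ a stably rational cubic of \cite{TZ}.
\end{rem}

\begin{rem}\label{rem:numberfields}
We do not know whether some $X_n$ with $n\in\ZZ$, or any smooth cubic threefold over $\overline{\QQ}$, fails to be stably rational over $\CC$. Our argument uses three curves in characteristic $2$ lying on a normal scheme which is flat over $\ZZ$. Such a scheme has dimension at least $2$, so the method needs one transcendental parameter.
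\end{rem}

\end{document}
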